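# Congruence testing in O(n log n) time in every fixed dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic algorithm that decides whether two $n$-point sets in $\mathbb R^d$ are congruent in $O(n\log n)$ time, for every fixed $d$. This is optimal, and it proves a long-standing conjecture previously known only for $d\le4$. The algorithm also computes a canonical form and the symmetry group. We further show that, for rational inputs in any fixed dimension, congruence can be decided with two passes and polylogarithmic space in the turnstile streaming model. The previous bound in three dimensions was six passes and about $n^{5/6}$ space.

## 1. Introduction

Two finite sets in $\mathbb R^d$ are *congruent* if an isometry maps one onto the other. Points may carry labels from an ordered set, which the isometry must preserve. This covers multisets.

### Previous results

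Deciding congruence requires $\Omega(n\log n)$ algebraic operations and comparisons, already for $d=1$. It has been conjectured that $O(n\log n)$ time suffices for every fixed $d$; see Kim and Rote [14, §4]. The known upper bounds in the real RAM were as follows.

| Dimension | Time | Source |
|---|---|---|
| $2$ | $O(n\log n)$ | Manacher, 1976 [15] |
| $3$ | $O(n\log n)$ | Atkinson, 1987 [4] |
| $d\ge3$ | $O(n^{d-2}\log n)$ | Alt, Mehlhorn, Wagener and Welzl, 1988 [2] |
| $d\ge6$ | $O(n^{\lfloor d/2\rfloor/2}\log n)$, randomized | Akutsu, 1998 [1], with an idea of Matoušek; see [14] |
| any $d$ | $O(n^{\lceil d/3\rceil}\log n)$ | Brass and Knauer, 2000 [7] |
| $4$ | $O(n\log n)$ | Kim and Rote, 2016 [14] |

For $d=5$ the best bounds were $O(n^2\log n)$ deterministically and $O(n^{3/2}\log n)$ with randomization. In a separate line of work, Evdokimov and Ponomarenko [11] and Arvind and Rattan [3] gave fixed-parameter algorithms. The latter takes time $d^{O(d)}$ times a polynomial in the bit length of a rational input.

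Chang, Cheung, Tsai and Wu [9] studied the streaming problem for rational coordinates of *height* at most $U$, meaning that numerators and denominators are at most $U$ in absolute value. They obtained three passes and polylogarithmic space for $d=2$, and six passes and $O(n^{5/6}\log^4U\log n)$ space for $d=3$. They left efficient congruence hashing in the turnstile model open, even in the plane.

### New results

We use the real RAM of [14]. It has exact arithmetic, comparisons, square roots and eigenvalues of $d\times d$ matrices (equivalently, roots of polynomials of degree at most $d$). It also has the usual operations on $O(\log n)$-bit integers. We never round a real number to an integer. Throughout, $n\ge2$.

**Theorem 1.** Let $d\ge2$. Given a labelled set $A$ of $n$ points in $\mathbb R^d$, a deterministic algorithm computes the following in time $d^{O(d^3)}\,n\log n$:

* (a) an isometry $\gamma_A$, such that $\gamma_A(A)=\gamma_B(B)$ if and only if $A$ and $B$ are congruent;
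* (b) generators for the symmetry group of $A$, acting on its affine hull.

Part (a) also holds for orientation-preserving congruence. For fixed $d$, one can decide congruence and find a congruence in $O(n\log n)$ time using only $+,-,\times,\div$ and comparisons on reals.

So the complexity of congruence testing is $\Theta(n\log n)$ in every fixed dimension.

**Theorem 2.** Fix $d$. Suppose a nonempty multiset of at most $n$ points is given by a stream of insertions and deletions of points of $\mathbb Q^d$ of height at most $U$. A randomized two-pass algorithm computes a sketch of it using
$$(\log nU)^{O(d^2)}\log(2/\delta)$$
bits of space, up to a factor depending on $d$. For any two such multisets, their sketches under the same random seed suffice, with probability at least $1-\delta$, to decide congruence and to output a congruence if one exists. Reflections may be allowed or forbidden.

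For $m$ multisets, take error $\delta/m^2$ and give each multiset the index of the first one congruent to it. This solves the congruence hashing problem of [9] in the turnstile model, with polylogarithmic space per multiset, in every fixed dimension. For $d=2$, the three-pass tests of [9] use less space than ours.

### The idea

One would like to attach a short list of orthonormal frames to $A$, in a way that commutes with isometries. This is impossible in general. A union of $d/2$ regular polygons in orthogonal planes can have $\Theta(n^{d/2})$ symmetries, and these act freely on frames.

Instead we pass to $\mathbb C^d$ and attach to $A$ a *bounded* number of decompositions into orthogonal complex lines. There are two steps.

1. Two very close subspaces have noncommuting projectors. This lets us extend partial frames at a constant-factor cost in their number. We end with either boundedly many subspaces or $O(n)$ full frames.
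2. Given many full frames, a commutator inequality yields either boundedly many subspaces or an invariant test that discards at least half of the frames.

Once the lines are fixed, the remaining group is a torus, which we handle by string matching.

Pruning by closest pairs comes from [4, 1, 7], and closest pairs of 2-planes are used in [14]. The commutator inequality is adapted from the Bieberbach–Frobenius proof of Jordan's theorem on finite linear groups (see [10, §36]). Here it is applied to sets that need not be groups. Canonization by cosets follows Babai and Luks [5]. The proof of Theorem 2 is independent of the rest. It uses modular moments and fingerprints, as in [9], together with a $p$-adic rigidity lemma.

## 2. Preliminaries

Matrices carry the Frobenius norm, which is submultiplicative and unitarily invariant. Complex numbers, matrices and lists are ordered lexicographically by their real coordinates. Sets are stored sorted and without repetition. We identify a subspace with its orthogonal projector.

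A *$k$-frame* is a complex $d\times k$ matrix with orthonormal columns. An element $g\in\mathrm U(d)$ acts on frames by $x\mapsto gx$ and on projectors by $P\mapsto gPg^*$. A procedure is *equivariant* if applying $g$ to its input applies $g$ to its output, considered as a set.

A *closest pair* of a finite set is an ordered pair of distinct elements at minimum distance. Put
$$\kappa=3^{2d^2},\qquad K=(1+4d)^{2d^2},\qquad \varepsilon=\frac1{2\sqrt d}.$$
We use four standard facts.

**(F1)** In a finite set of $d\times d$ matrices, each element has at most $\kappa$ closest-pair partners. Among more than $K$ matrices of norm at most $\sqrt d$, some two are at distance less than $\varepsilon$.

Both statements follow by comparing volumes: a ball of radius $R$ in $\mathbb R^D$ contains at most $(1+2R/r)^D$ points at mutual distance at least $r$.

**(F2)** All closest pairs among $m$ such matrices can be listed in time $d^{O(d^2)}m\log m$.

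Indeed, Callahan and Kosaraju [8] compute a well-separated pair decomposition of $m$ points in $\mathbb R^D$ in time $D^{O(D)}m\log m$. This is a list of pairs of subsets such that any two points lie on opposite sides of some pair. In each pair, both diameters are smaller than the distance between the two subsets. Every closest pair therefore appears as a pair of singletons.

**(F3)** Distinct commuting orthogonal projectors are at distance at least $1$.

Their difference is a nonzero Hermitian matrix with eigenvalues in $\{0,\pm1\}$.

**(F4)** A distance-preserving bijection between finite subsets of $\mathbb R^d$ extends to an isometry. It can be computed by $O_d(1)$ rational operations from an affine basis $a_0,\dots,a_r$ of the first set and its image $b_0,\dots,b_r$. If $r<d$, either orientation can be achieved.

Translate $a_0$ to $b_0$. Then, for $i=1,\dots,r$, reflect in the bisector of $b_i$ and the current image of $a_i$, if they differ. This reflection fixes $b_0,\dots,b_{i-1}$. If $r<d$, we may also reflect in a hyperplane containing all the $b_i$.

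## 3. Finding boundedly many systems of axes

For $d\ge2$, a *splitting family* is a nonempty set of at most $K$ subspaces of $\mathbb C^d$, each different from $0$ and $\mathbb C^d$. Labels are ignored in this section.

**Lemma 3 (lifting).** Let $d\ge2$, and let $A$ be a spanning set of at most $n$ points in $\mathbb C^d$. An equivariant procedure computes, in time $d^{O(d^3)}n\log n$, either a splitting family or a nonempty set $X\subset\mathrm U(d)$ with $|X|\le\kappa^dn$.

*Proof.* Start with the set of 1-frames $X_1=\{a/\|a\|:a\in A,\ a\ne0\}$. Given a nonempty set $X_k$ of $k$-frames with $k<d$, form the set of their spans,
$$Y=\{xx^*:x\in X_k\}.$$
If $|Y|\le K$, output $Y$.

Otherwise, consider each closest pair $(P,Q)$ of $Y$ and each $x\in X_k$ with $xx^*=P$. We claim that
$$(I-P)Qx\ne0.$$
If not, then $QP=PQP$, and taking adjoints gives $PQ=QP$. But $0<\|P-Q\|<\varepsilon<1$ by (F1), contradicting (F3).

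Normalize the first nonzero column of $(I-P)Qx$ and append it to $x$. This column is orthogonal to the range of $P$, so the result is a $(k+1)$-frame. Let $X_{k+1}$ consist of all frames obtained in this way. It is nonempty, and $|X_{k+1}|\le\kappa|X_k|$ by (F1). If we reach $k=d$, output $X_d$.

Applying $g$ to the input replaces $(I-P)Qx$ by $g(I-P)Qx$, so the procedure is equivariant. The time bound follows from (F2). ∎

**Lemma 4 (halving).** Let $d\ge2$. Given a nonempty set $X\subset\mathrm{SU}(d)$ of size $m$, an $\mathrm{SU}(d)$-equivariant procedure computes a splitting family in time $d^{O(d^2)}m\log(2m)$.

*Proof.* Repeat the following steps.

1. If $|X|\le K$, output the lines spanned by the first columns of the elements of $X$, and stop.
2. Let $s$ be the least matrix $x^*y$ over all closest pairs $(x,y)$ of $X$. Let $E$ be the projector onto the eigenspace of the least eigenvalue of $s$.
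3. Form $Y=\{xEx^*:x\in X\}$. If $|Y|\le K$, output $Y$ and stop.
4. Let $F$ be the least matrix $x^*Qx$, over all $x\in X$ and all $Q$ such that $(xEx^*,Q)$ is a closest pair of $Y$.
5. Form $X'=\{x\in X:xFx^*\in Y\}$. Replace $X$ by the smaller of $X'$ and $X\setminus X'$, choosing $X'$ in a tie.

Replacing $X$ by $gX$ leaves $s$, $E$ and $F$ unchanged. Hence the procedure is equivariant.

*The output of Step 3 is a splitting family.* By (F1), $0<\|s-I\|<\varepsilon$. A scalar matrix $\omega I\ne I$ in $\mathrm{SU}(d)$ has $\omega^d=1$, so
$$\|\omega I-I\|\ge2\sqrt d\,\sin(\pi/d)\ge4/\sqrt d>\varepsilon.$$
Thus $s$ is not scalar, and $E\ne0,I$.

*Both sets in Step 5 are nonempty.* The frame $x$ that defines $F$ lies in $X'$. Now take a closest pair of $X$ of the form $(x_0,x_0s)$. We show that its two members cannot both lie in $X'$.

Let $\eta$ be the minimum distance in $Y$. Then $\|F-E\|=\eta$, and $0<\eta<1$ by (F1). Since $s$ commutes with $E$,
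$$sF-Fs=(s-I)(F-E)-(F-E)(s-I).$$
Therefore
$$\|sFs^*-F\|=\|sF-Fs\|\le2\|s-I\|\,\eta<\eta. \tag{1}$$

Suppose that $x_0$ and $x_0s$ both lie in $X'$. Then $x_0Fx_0^*$ and $x_0sFs^*x_0^*$ both lie in $Y$. By (1) their distance is less than $\eta$, so they are equal. Hence $F$ commutes with $s$. The projector $E$ is a polynomial in $s$, so $F$ commutes with $E$. This contradicts (F3).

Each complete round thus leaves a nonempty set of at most half the size. A round costs $d^{O(d^2)}|X|\log|X|$: Steps 2 and 4 use (F2), Step 4 has at most $\kappa|X|$ candidates, and Step 5 uses binary search. Summing the geometric series gives the time bound. ∎

An *axis system* in $\mathbb C^d$ is an ordered $d$-tuple of mutually orthogonal complex lines through the origin.

**Proposition 5.** Given a spanning set $A$ of at most $n$ points in $\mathbb C^d$, an equivariant procedure computes a nonempty set $\mathcal L(A)$ of at most $K^{d-1}$ axis systems in time $d^{O(d^3)}n\log n$.

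*Proof.* For $d=1$ there is only one axis system. For $d\ge2$, we first compute a splitting family. Apply Lemma 3. If it returns a set $X$ of frames, apply Lemma 4 to
$$\widehat X=\{\lambda x:x\in X,\ \lambda^d\det x=1\}\subset\mathrm{SU}(d),$$
which has size at most $d|X|$.

This is equivariant under all of $\mathrm U(d)$. Write $g=\mu h$ with $\mu$ scalar and $h\in\mathrm{SU}(d)$. Then $\widehat{gX}=h\widehat X$, and $g$ and $h$ act identically on subspaces.

For each $W$ in the splitting family, project $A$ onto $W$ and onto $W^\perp$. The projections span these subspaces. Recurse on both, using arbitrary orthonormal bases. By equivariance in lower dimensions, the resulting lines do not depend on the bases. Output all concatenations of an axis system of $W$ with one of $W^\perp$.

By induction, each $W$ contributes at most $K^{\dim W-1}K^{d-\dim W-1}=K^{d-2}$ systems, so there are at most $K^{d-1}$ in total. The recursion has at most $(2K)^d=d^{O(d^3)}$ calls, each on at most $n$ points. ∎

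## 4. Canonical forms under a torus

Let an abelian group $\Gamma$, written additively for now, act on a class of objects. An *anchor* is a rule that assigns to each object $S$ a coset $\alpha(S)\subseteq\Gamma$ of its stabilizer, such that
$$\alpha(S+v)=\alpha(S)+v\qquad(v\in\Gamma).$$
The *normal form* of $S$ is $S-c$ for $c\in\alpha(S)$. It does not depend on $c$, and it is the same for all translates of $S$.

### Computing with cosets

Let $\Gamma=\mathbb Z_{N_1}\times\dots\times\mathbb Z_{N_k}$ with all $N_j\le n$. Order it lexicographically, using the representatives $0,\dots,N_j-1$.

We store a coset as one element together with a triangular (Hermite) basis for the preimage of its subgroup in $\mathbb Z^k$. From $O(k)$ generators, such a basis is obtained by eliminating one coordinate at a time with Euclid's algorithm. The lattice contains each $N_je_j$, so entries can be kept reduced, and the cost is $k^{O(1)}\log n$. The least element of a coset is then found by reducing its coordinates in order.

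For cosets $C_1,C_2$ of subgroups $H_1,H_2$, define their *merge* by
$$C_1\wedge C_2=C_1\cap(C_2-z),\qquad z=\min(C_2-C_1).$$
It is nonempty, so it is a coset of $H_1\cap H_2$. It also satisfies
$$(C_1+v)\wedge(C_2+v)=(C_1\wedge C_2)+v.$$
To compute it in time $k^{O(1)}\log n$, triangularize the coset $\{(y-x,x):x\in C_1,\ y\in C_2\}$ in $\Gamma\times\Gamma$, and read off the elements whose first component is least.

Consequently, merging the anchors of $S_1,\dots,S_t$ from left to right gives an anchor for the ordered list $(S_1,\dots,S_t)$ under simultaneous translation.

**Lemma 6.** There is an anchor for nonempty subsets $S\subseteq\Gamma$ with $|S|\le n$ that is computable in time $(k+1)^{O(1)}|S|\log n$.

*Proof.* Use induction on $k$, the case $k=0$ being trivial. Write $\Gamma=\mathbb Z_{N_1}\times\Gamma'$. Recursively compute the anchor and normal form of each nonempty slice $S_u=\{v:(u,v)\in S\}$.

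For each normal form $R$ that occurs, let $S^R\subseteq S$ be the union of the sets $\{u\}\times S_u$ whose slice has normal form $R$. Order these parts by $R$. This ordered partition commutes with translation. So it suffices to anchor each $S^R$ and merge the results.

Fix $R$, and let $H\le\Gamma'$ be its stabilizer. Let $u_0,\dots,u_{m-1}$ be the positions of its slices in cyclic order. With indices modulo $m$, put
$$D_i=\{u_i\}\times\alpha(S_{u_i}),\qquad w_i=\min(D_{i+1}-D_i).$$
The $D_i$ are cosets of $0\times H$, and $D_{i+1}=D_i+w_i$. Together with $R$, they determine $S^R$. Translating $S^R$ translates all the $D_i$ and preserves their cyclic order, so it changes the word $w$ only by a cyclic shift.

Reindex so that $w$ is its own least cyclic shift, and let $\ell\mid m$ be its least cyclic period. Both steps take $O(m)$ comparisons by standard string matching [6]. Define
$$\alpha(S^R)=D_0\cup D_\ell\cup\dots\cup D_{m-\ell}.$$
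This is the union of the $D_i$ over all starting positions of the least cyclic shift, so it commutes with translation.

An element $g$ stabilizes $S^R$ exactly when there is an $r$ with $D_i+g=D_{i+r}$ for all $i$. This condition holds exactly when $\ell\mid r$ and $D_0+g=D_r$. Hence $\alpha(S^R)$ is a coset of the stabilizer of $S^R$. That stabilizer is generated by $0\times H$ and any one element of $D_\ell-D_0$.

At each of the $k$ levels of recursion, the sets have total size $|S|$. A level uses $O(|S|)$ coset operations, and it sorts points and lists of total length $|S|$. Mergesort does the latter in time $O(k|S|\log n)$, since a comparison of two lists can be charged to the one that is output. ∎

Let $T\le\mathrm U(d)$ be the group of diagonal unitary matrices. We now return to multiplicative notation.

**Proposition 7.** For the action of $T$ on labelled spanning sets $A$ of $n$ points in $\mathbb C^d$, there is an anchor $\alpha(A)$ computable in time $d^{O(1)}n\log n$. It is given by one element and at most $d$ generators of the stabilizer.

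*Proof.* For each coordinate $j$, consider the nonempty set of phases
$$\{a_j/|a_j|:a\in A,\ a_j\ne0\}.$$
Sort it around the unit circle and form the cyclic word of ratios of consecutive phases. *Mark* the phases at which the least cyclic shift starts. By periodicity of the word, the marks form a coset $M_j$ of the group of $N_j$-th roots of unity, for some $N_j\le n$.

We have $M_j(tA)=t_jM_j(A)$ for $t\in T$. So the stabilizer of $A$ in $T$ lies in
$$\Gamma=\{t\in T:t_j^{N_j}=1\text{ for all }j\}\cong\textstyle\prod_j\mathbb Z_{N_j}.$$
Choose any $\beta\in T$ with $\beta_j\in M_j$ for all $j$, and set $A'=\beta^{-1}A$.

Each nonzero coordinate of a point $z\in A'$ has a unique expression
$$z_j=e^{2\pi iu_j/N_j}\,r_j,\qquad u_j\in\mathbb Z_{N_j},\quad 0\le\arg r_j<2\pi/N_j.$$
It is found by binary search among the rotated marks $\beta_j^{-1}M_j$. Put $r_j=0$ if $z_j=0$.

Group the points by the $\Gamma$-invariant key $(\text{label},r_1,\dots,r_d)$, and order the groups by key. Through the coordinates $u_j$, each group is a subset of $\prod_{j:r_j\ne0}\mathbb Z_{N_j}$, on which $\Gamma$ acts by translation. Anchor each group by Lemma 6, take preimages in $\Gamma$, and merge. This gives an anchor $C(A')$ for the action of $\Gamma$.

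Set $\alpha(A)=\beta\,C(\beta^{-1}A)$. Any other choice of $\beta$ differs by an element of $\Gamma$ and gives the same coset. For $tA$ we may choose $t\beta$, so $\alpha(tA)=t\alpha(A)$. ∎

## 5. Proof of Theorem 1

**The unitary problem.** First let $A$ be a labelled spanning set in $\mathbb C^d$. For each axis system $L\in\mathcal L(A)$, choose $u\in\mathrm U(d)$ whose columns span its lines in order, and put
$$\mathcal F_L=u\,\alpha(u^{-1}A).$$
Any other choice has the form $ut$ with $t\in T$, and it gives the same set. Hence $\mathcal F(A)=\bigcup_L\mathcal F_L$ satisfies
$$\mathcal F(gA)=g\mathcal F(A)\qquad(g\in\mathrm U(d)). \tag{2}$$

We do not list $\mathcal F(A)$. The labelled set $f^{-1}A$ is the same for all $f\in\mathcal F_L$, so we compute it for one representative $f_L$ and sort it. Let $Z(A)$ be the least of these at most $K^{d-1}$ lists, and let $f$ be a representative attaining it. By (2), $Z(gA)=Z(A)$. Since $Z(A)$ is a unitary image of $A$, it is a canonical form.

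The frames in $\mathcal F(A)$ that attain $Z(A)$ are exactly the elements of $\operatorname{Sym}(A)f$. One inclusion follows from (2). For the other, $f'^{-1}A=f^{-1}A$ implies $f'f^{-1}\in\operatorname{Sym}(A)$. So $\operatorname{Sym}(A)$ is generated by the elements $f_Lf^{-1}$ and the groups $u\operatorname{Stab}_T(u^{-1}A)u^{-1}$, over all $L$ attaining the minimum.

By Propositions 5 and 7, the total time is $d^{O(d^3)}n\log n$.

**Real inputs.** Translate the centroid of $A$ to the origin. Choose orthonormal coordinates on its span, of dimension $r$, and run the unitary algorithm on $A\subset\mathbb R^r\subset\mathbb C^r$. The list $Z(A)$ depends only on the congruence class of the input.

Apply Gram–Schmidt to this list, skipping dependent vectors. We get a matrix $v\in\mathrm U(r)$ that depends only on $Z(A)$. All inner products between points of $Z(A)$ are real, so $v^{-1}Z(A)\subset\mathbb R^r$.

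A unitary matrix that maps a real spanning set to real vectors is real. Therefore $v^{-1}f^{-1}$ is real orthogonal, and so is every unitary symmetry of $A$. Extending to an isometry of $\mathbb R^d$ that maps $A$ into $\mathbb R^r\times0$ gives $\gamma_A$. This proves (a) and (b).

**Orientation.** If $r<d$, or if some generator has determinant $-1$, we know an orientation-reversing isometry that preserves $A$. Precompose $\gamma_A$ with it if necessary. Otherwise, the sign of $\det\gamma_A$ is invariant under orientation-preserving motions of $A$. When this sign is negative, follow $\gamma_A$ by a fixed reflection. In both cases we get a canonical form under orientation-preserving isometries.

**Eliminating roots.** Fix $d$. After centring, every real number used by the algorithm is the value of one of finitely many semialgebraic functions, defined over $\mathbb Q$, at a tuple of $O_d(1)$ centred input points. This holds for the following reasons.

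* Lemma 3 and Proposition 5 have depth at most $d$.
* The loop in Lemma 4 passes only a subset of $X$ to its next round.
* The construction in (F2) only compares expressions in point coordinates and corners of bounding boxes.
* Lemma 6 uses only integers, and every root of unity in Proposition 7 is a quotient of two marks.

Store the name of the function and the tuple in place of each number. By Tarski's quantifier elimination [16], each comparison becomes a fixed Boolean combination of polynomial sign conditions, which takes $O_d(1)$ arithmetic operations. Comparing two canonical forms in this way decides congruence and gives the point correspondence. Then (F4) gives the isometry. ∎

## 6. Proof of Theorem 2

In this section constants may depend on $d$, except in the exponent $O(d^2)$. Assume $U\ge2$ and put $k=2\lceil\log_2n\rceil$. Let $\mathbb Z_{(p)}$ be the ring of *$p$-integral* rationals, those whose denominator is prime to $p$.

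The first pass records low-degree moments separately in each residue class modulo a small prime. The next lemma shows that these moments have no infinitesimal affine symmetry. An affine vector field $\xi(x)=Mx+b$ acts on polynomials by $\xi f=\sum_j\xi_j\partial_jf$.

**Lemma 8.** Let $p$ be an odd prime. Put $e_0=0$, and let $e_1,\dots,e_r$ be the standard basis of $\mathbb Q^r$. For $0\le i\le r$, let $A_i$ be a nonempty multiset of at most $n$ points in $e_i+p\mathbb Z_{(p)}^r$. For every nonzero rational affine vector field $\xi$, there are an index $i$ and a rational polynomial $f$ of degree at most $k$ with
$$\sum_{a\in A_i}(\xi f)(a)\ne0.$$

*Proof.* Scale $\xi$ so that its coefficients are $p$-integral and not all divisible by $p$. Then $\xi(e_i)\not\equiv0\pmod p$ for some $i$. Translate $e_i$ to the origin and change coordinates by an element of $\mathrm{GL}_r(\mathbb Z_{(p)})$. We may then assume that $A_i\subset p\mathbb Z_{(p)}^r$ and $\xi=\partial_1+\zeta$, where $\zeta$ is a $p$-integral combination of the fields $x_a\partial_b$.

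Let $\mathcal M_j$ be the $\mathbb Z_{(p)}$-span of the polynomials $x^\nu/\nu!$ with $|\nu|=j$. Then $\zeta\mathcal M_j\subseteq\mathcal M_j$, and $\partial_1$ maps $\mathcal M_{j+1}$ onto $\mathcal M_j$. Start with $f_1=x_1$, and choose $f_{j+1}\in\mathcal M_{j+1}$ with $\partial_1f_{j+1}=-\zeta f_j$. For $f=f_1+\dots+f_k$ the sum telescopes:
$$\xi f=1+\zeta f_k.$$

We have $v_p(\nu!)\le|\nu|/(p-1)\le|\nu|/2$. So every value of $\zeta f_k\in\mathcal M_k$ on $A_i$ is divisible by $p^{k/2}$. The sum in the lemma is therefore congruent to $|A_i|$ modulo $p^{k/2}$. It is nonzero because $0<|A_i|\le n<p^{k/2}$. ∎

### The algorithm

Let $C$ be a large constant, and let $\mathcal P$ consist of the first $\lceil C\log U\rceil$ odd primes. Choose a uniformly random prime $q$ between $(nU/\delta)^C$ and twice that number. A bar denotes reduction modulo $q$. For large $C$, reduction is defined and injective on all the rationals of height $U^{O(1)}$ that occur below.

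Let $G$ be the group of maps $x\mapsto Rx+t$ on $\mathbb F_q^d$ with $R^{\mathsf T}R=I$. If reflections are forbidden, also require $\det R=1$.

**First pass.** Maintain the matrix $\sum_{a\in A}(1,a)(1,a)^{\mathsf T}$ modulo $q$. Over $\mathbb Q$ it has rank $r+1$, where $r$ is the affine dimension of $A$. If reduction preserves this rank, its column space modulo $q$ is the span of the vectors $(1,\bar a)$. It then determines the affine hull $V$ of $\bar A$.

For $p\in\mathcal P$ and $c\in\mathbb F_p^d$, let $A_c$ consist of the $p$-integral points of $A$ that reduce to $c$ modulo $p$. Maintain the functional
$$\mu_c(f)=\sum_{a\in A_c}f(\bar a),\qquad f\in\mathbb F_q[x_1,\dots,x_d],\quad\deg f\le k,$$
through its values on monomials. Let $\Sigma_p(A)$ consist of $V$ and the *unordered* multiset of these $p^d$ functionals. The group $G$ acts on such summaries by $V\mapsto hV$ and $(h\mu)(f)=\mu(f\circ h)$.

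**Between the passes.** For each $p$, enumerate the $h\in G$ that minimize $h\Sigma_p(A)$ in a fixed order. Keep one minimizer for each distinct restriction $h|_V$. If there are more than $(pk)^{d(d+1)}$ restrictions, discard $p$.

**Second pass.** For each retained $h$, compute a polynomial fingerprint [13] of the multiset $h\bar A$. Explicitly, number the points of $\mathbb F_q^d$ and evaluate $\sum_{a\in A}z^{\operatorname{index}(h\bar a)}$ at a shared random element $z$ of a prime field of sufficiently large size $(nU/\delta)^{O(1)}$.

The sketch consists of $V$, the retained maps and their fingerprints. We declare $A$ and $B$ congruent if their sketches share a fingerprint.

All streamed quantities are linear in the multiplicities, so deletions are supported. Each $p\in\mathcal P$ is $O(\log^2U)$, and each field element takes $O(\log(nU/\delta))$ bits. This gives the space bound. The computation outside the passes is exhaustive search, in time polynomial in $nU/\delta$.

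### Correctness

Fix $A$ and $B$. Distinct multisets give distinct fingerprint polynomials of degree at most $q^d$. By a union bound, with probability at least $1-\delta/2$ no two of the distinct multisets being compared have equal fingerprints.

We also need reduction modulo $q$ to preserve the ranks of at most three fixed rational matrices: the first-pass matrices of $A$ and $B$, and a Jacobian specified below. In each case it suffices that one nonzero minor, of bit length $O(nk\log U)$, stays nonzero. This excludes $O(nk\log U)$ primes, so for large $C$ it fails with probability at most $\delta/2$. Assume that neither failure occurs.

**Soundness.** Suppose $h\bar A=h'\bar B$. Then $h'^{-1}h$ induces a multiplicity-preserving bijection $A\to B$ that preserves squared distances modulo $q$. These have height $U^{O(1)}$, so they are preserved exactly. By (F4), the bijection extends to a rational isometry $g$ of height $U^{O(1)}$.

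If reflections are forbidden, $g$ can be taken to preserve orientation. For $r<d$ this is part of (F4), and for $r=d$ it follows from $\bar g=h'^{-1}h$.

To output a congruence, search for an allowed rational isometry within this height bound whose reduction agrees with $h'^{-1}h$ on $V$. One exists. Any such isometry maps $A$ to $B$, by injectivity of reduction.

**Completeness.** Suppose $B=gA$. By (F4), we may take $g$ rational of height $U^{O(1)}$. Fix an affine basis $a_0,\dots,a_r\in A$. All but $O(\log U)$ primes $p$ have both of the following properties:

* $g$ and $g^{-1}$ are $p$-integral;
* the $a_i$ are $p$-integral and affinely independent modulo $p$.

Fix such a prime $p\in\mathcal P$, independently of $q$. Then $g$ permutes the residue classes modulo $p$, so $\Sigma_p(B)=\bar g\,\Sigma_p(A)$. The minimizers for $B$ are the maps $h\bar g^{-1}$, where $h$ is a minimizer for $A$. The two sketches therefore share a fingerprint unless $p$ is discarded. The number of restrictions is the same for $A$ and $B$, so it remains to bound it for $A$.

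This number is the order of the group induced on $V$ by the stabilizer of $\Sigma_p(A)$. Let $A_i$ be the residue class containing $a_i$, and let $\mu_i$ be its functional. The stabilizer permutes at most $p^d$ functionals. So its subgroup fixing $\mu_0,\dots,\mu_r$ has index at most $p^{d(r+1)}$.

Use affine coordinates in which $a_i=e_i$. By the choice of $p$, we have $A_i\subset e_i+p\mathbb Z_{(p)}^r$. The restriction $s$ to $V$ of any element of that subgroup is an invertible affine map satisfying
$$\sum_{a\in A_i}f(s\bar a)=\sum_{a\in A_i}f(\bar a)\qquad(0\le i\le r,\ f\text{ a monomial of degree}\le k). \tag{3}$$
These are equations of degree at most $k$ in the $r(r+1)$ coefficients of $s$.

Their Jacobian at the identity is the reduction of the rational linear map
$$\xi\longmapsto\Big(\sum_{a\in A_i}(\xi f)(a)\Big)_{i,f}.$$
This map is injective by Lemma 8, and it is the third matrix whose rank we required $q$ to preserve. Hence the identity is an isolated solution of (3) over the algebraic closure of $\mathbb F_q$. Composition with an invertible solution is an automorphism of the solution set, so every invertible solution is isolated.

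By Bézout's inequality [12], equations of degree at most $k$ in $m$ unknowns have at most $k^m$ isolated solutions. The number of restrictions is thus at most
$$p^{d(r+1)}k^{r(r+1)}\le(pk)^{d(d+1)},$$
and $p$ is not discarded. ∎

## References

1. T. Akutsu. On determining the congruence of point sets in $d$ dimensions. *Comput. Geom.* 9 (1998), 247–256.
2. H. Alt, K. Mehlhorn, H. Wagener, E. Welzl. Congruence, similarity, and symmetries of geometric objects. *Discrete Comput. Geom.* 3 (1988), 237–256.
3. V. Arvind, G. Rattan. The parameterized complexity of geometric graph isomorphism. IPEC 2014; see also ECCC TR14-070.
4. M. D. Atkinson. An optimal algorithm for geometrical congruence. *J. Algorithms* 8 (1987), 159–172.
5. L. Babai, E. M. Luks. Canonical labeling of graphs. STOC 1983, 171–183.
6. K. S. Booth. Lexicographically least circular substrings. *Inform. Process. Lett.* 10 (1980), 240–242.
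7. P. Brass, C. Knauer. Testing the congruence of $d$-dimensional point sets. SoCG 2000, 310–314.
8. P. B. Callahan, S. R. Kosaraju. A decomposition of multidimensional point sets with applications to $k$-nearest-neighbors and $n$-body potential fields. *J. ACM* 42 (1995), 67–90.
9. Y.-C. Chang, T.-M. Cheung, M.-T. Tsai, T.-A. Wu. Efficient streaming algorithms for two-dimensional congruence testing and congruence hashing. arXiv:2602.12667 (2026).
10. C. W. Curtis, I. Reiner. *Representation Theory of Finite Groups and Associative Algebras.* Interscience, 1962.
11. S. Evdokimov, I. Ponomarenko. On the geometric graph isomorphism problem. *J. Pure Appl. Algebra* 117–118 (1997), 253–276.
12. J. Heintz. Definability and fast quantifier elimination in algebraically closed fields. *Theoret. Comput. Sci.* 24 (1983), 239–277.
13. R. M. Karp, M. O. Rabin. Efficient randomized pattern-matching algorithms. *IBM J. Res. Dev.* 31 (1987), 249–260.
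14. H. Kim, G. Rote. Congruence testing of point sets in 4 dimensions. arXiv:1603.07269; conference version in SoCG 2016.
15. G. Manacher. An application of pattern matching to a problem in geometrical complexity. *Inform. Process. Lett.* 5 (1976), 6–7.
16. A. Tarski. *A Decision Method for Elementary Algebra and Geometry.* University of California Press, 1951.
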